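\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[shortlabels]{enumitem}
\usepackage{empheq}
\usepackage[in]{fullpage}
\usepackage[numbers]{natbib}
\usepackage{hyperref}
\spnewtheorem{Fact}{Fact}[section]{\bfseries}{\itshape}
\spnewtheorem{Assumption}{Assumption}{\bfseries}{\itshape}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\numberwithin{definition}{section}
\numberwithin{remark}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\1{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\bs{\bar{s}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{Uncoupled Price Adjustment for Gross Substitutes Markets\\ with Polynomial-Time Recovery of Competitive Equilibrium}
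\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Uncoupled Price Adjustment for Gross Substitutes Markets}
\institute{}
\maketitle

\begin{abstract}
In t\^atonnement, the price of a good responds only to the demand for that good. The known convergence bounds for such processes grow polynomially with the elasticity of demand or with $1/\epsilon$, while the polynomial-time algorithms for markets with weak gross substitutes (WGS) need a central coordinator. This paper shows that the coordinator can be removed. We give one deterministic rule, run separately by every seller, in which a seller observes only a noisy value of its own excess demand and stores $\cO(1)$ numbers. In every WGS exchange economy with $m$ goods and equilibrium prices in $[1,P]$, the rule reaches an $\epsilon$-competitive equilibrium (CE) in $\cO(m^6\log^4(mP/\epsilon))$ rounds. We assume nothing about the elasticity of demand, its continuity, or the connectivity of the market. The same bound holds for homothetic WGS Fisher markets and quasi-linear Fisher markets. For linear, quasi-linear, and spending constraint utilities, each seller can round its own price to an exact CE price after polynomially many rounds. With randomized starting prices, this holds however the buyers break ties, which answers a question of Bei, Garg, and Hoefer.
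\end{abstract}

\section{Introduction}
A \textit{competitive equilibrium} (CE) is a system of prices at which every agent buys a best affordable bundle and every good sells out. \citet{walras} introduced the notion together with an account of how markets might find it: a price rises when its good is over-demanded and falls otherwise. Equilibria exist under mild conditions \cite{ad}, but this process, called t\^atonnement, need not find them \cite{scarf}. It does converge in continuous time when goods are gross substitutes \cite{abh}. The weak form of this property (WGS) says that raising one price never lowers the demand for another good. It holds for linear and Cobb--Douglas utilities, for constant-elasticity-of-substitution (CES) utilities in the substitutes range, and for spending constraint utilities \cite{dv}.

For a central coordinator, WGS markets are tractable. If demand is Lipschitz continuous, an $\epsilon$-CE can be computed in time polynomial in $\log(1/\epsilon)$, either by the ellipsoid method \cite{cpv} or by the ascending-price algorithm of \citet{bgh}. If utilities are linear and known, an exact CE can be computed in strongly polynomial time \cite{orlin,gv}.

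T\^atonnement is attractive because it needs no such coordinator. \citet{cf} formalized this by letting the seller of a good see only the price, supply, and demand of that good, past and present; see also \cite{cfr}. We call such a process \textit{uncoupled}. They obtained a bound of order $E\log(1/\epsilon)$ for Fisher markets with elasticity at most $E$, and bounded elasticity also underlies the linear rates in \cite{ccd}. For linear utilities $E$ is infinite. There, \citet{ngk} proved a bound of $\tilde{\cO}(1/\epsilon)$ for Fisher markets. For general WGS exchange economies, the t\^atonnement of \citet{cmv} takes $\poly(1/\epsilon)$ rounds and uses global information.

\citet{cjs} recently improved the rate for linear and quasi-linear Fisher markets to $\tilde{\cO}(1/\sqrt{\epsilon})$ by smoothing the demand and adding momentum. They also recover the exact CE, using an oracle that reads all valuations, after $\tilde{\cO}(1/\Delta^*)$ iterations. Here $\Delta^*$ is a bang-per-buck gap that can be exponentially small in the input length. They ask for a polynomial bound and for extensions to other markets. The exact algorithm of \cite{bgh} for spending constraint utilities is polynomial, but it needs ties to be broken centrally and the utilities to be revealed at the end. Its authors pose the removal of these two requirements as an open problem. We are thus led to the following questions:
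\begin{enumerate}[itemindent=1em]
\item[\textbf{(Q1)}] \textit{Can uncoupled sellers reach an $\epsilon$-CE of a WGS market in a number of rounds polynomial in $\log(1/\epsilon)$, with no bound on the elasticity}?
\item[\textbf{(Q2)}] \textit{Can they reach an exact CE in polynomial time, without central tie-breaking and without access to the utilities}?
\end{enumerate}

\subsection{Technical Contributions}
We answer both questions positively. Our \textit{uncoupled price-adjustment method} (UPM) reaches an $\epsilon$-CE in $\cO(m^6\log^4(mP/\epsilon))$ rounds, where $m$ is the number of goods and $P$ bounds the range of prices (Theorem~\ref{th:main}). It does so in every WGS exchange economy, every homothetic WGS Fisher market, and every quasi-linear Fisher market. All sellers run the same deterministic rule, store $\cO(1)$ numbers of logarithmic length, and tolerate adversarial observation errors of size $\epsilon/\tilde{\cO}(m^7)$. To our knowledge, no uncoupled process was previously known to converge in polynomial time on these classes. Demand may be discontinuous, which the polynomial-time algorithms of \cite{cpv,bgh} for general WGS economies exclude even with a coordinator.

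The method rests on three ideas. First, averaging the demand over a chain of at most $m+1$ nearby price vectors makes it continuous and preserves WGS. Second, the sellers whose excess demand exceeds a threshold raise their prices together until some seller reaches the threshold. We show that the thresholds can follow a fixed schedule, so nobody has to compare the demands of different goods. The third idea handles the main obstacle: a seller who reaches the threshold has to stop the others, and cannot talk to them. It moves its price slightly up and down, and every seller who notices does the same. This alarm may fail to reach everyone. We prove, however, that the sellers it reaches and those it misses are then almost independent \textit{in both directions} (Lemma~\ref{le:decouple}), so the two groups may safely disagree. This is why we need neither connectivity nor large price swings.

To address (Q2), we show that for linear, quasi-linear, and spending constraint utilities, UPM approaches one particular CE of polynomial encoding length, even if the CE is not unique. Each seller then recovers its exact price by continued fractions (Theorem~\ref{th:exact}). This solves the problem posed in \cite{bgh}. It also gives, for a different process, the polynomial bound and the wider scope asked for in \cite{cjs}.

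Our results are theoretical. The polynomial is large, and we do not claim that UPM is competitive in practice. The sellers follow a prescribed rule and share a clock, whereas the process of \cite{cf} is asynchronous.

\subsection{Further Related Work}
The closest work is \cite{bgh}. Raising the prices of the most over-demanded goods, and measuring progress by a quadratic potential, comes from that paper and from its predecessors for linear markets \cite{dpsv,dm}. A similar step is used for matrix scaling in \cite{lsw}. Our averaging is interpolation on Kuhn's triangulation \cite{kuhn}, also known as the Lov\'asz extension \cite{lovasz}, which is known to preserve monotonicity; see, e.g., \cite[Appendix C]{dfh}.

Our alarm resembles the spread of discontent in trial-and-error learning in games \cite{young,myp}. In general games, uncoupled procedures can need exponential time \cite{hm}. What makes a polynomial bound possible here is the two-way independence mentioned above, which in exchange economies follows from WGS, homogeneity, and Walras's law.

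Other decentralized methods let the buyers keep state. They include proportional response \cite{bdx} and the auction algorithm of \citet{ghv} for WGS demands, whose bounds are polynomial in $1/\epsilon$. For markets with chores, \citet{ckmn} give an uncoupled process that takes $\cO(1/\epsilon^2)$ rounds for CES disutilities.

\paragraph{Organization.} Sec.~\ref{sec:model} defines the markets and the information available to sellers. Sec.~\ref{sec:formulation} introduces the averaged surplus and the decoupling lemma. Sec.~\ref{sec:upm} presents and analyzes UPM, and Sec.~\ref{sec:exact} recovers the exact CE. Sec.~\ref{sec:conclusion} concludes. Proofs omitted from the text are in the appendix.

\paragraph{Notation.} We write $[m]=\{1,\ldots,m\}$ and assume $m\geq2$. For $T\subseteq[m]$, $\1_T$ is the indicator vector of $T$, and $\1=\1_{[m]}$. For a vector $u$, we write $u_T=\sum_{j\in T}u_j$ and $u^+=\max\{u,0\}$. Inequalities, maxima, minima, floors, and ceilings of vectors are coordinatewise. A dyadic interval is one of the form $[k2^{-d},(k+1)2^{-d}]\subseteq[0,1]$ with integers $k,d$.

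\section{Preliminary: Markets, CE, and Uncoupled Processes}\label{sec:model}
There are $m$ divisible goods, each with unit supply and its own seller. At prices $p\in\R^m_{>0}$, let $z_j(p)\geq-1$ be the excess demand for good $j$. Its value $s_j(p)=p_jz_j(p)$ is the \textit{surplus} of $j$, and $b_j(p)=s_j(p)+p_j$ is the money spent on $j$.
\begin{definition}[WGS Market]\label{def:market}
A market is a WGS market if $s_j(p)\leq s_j(p')$ whenever $p\leq p'$ and $p_j=p'_j$, and if it is of one of the following types:
\begin{enumerate}[label={{\rm (M\arabic*).}},itemsep=0.5pt,leftmargin=*]
\item Exchange economy: $s_{[m]}(p)=0$ and $s(tp)=ts(p)$ for all $t>0$.
\item Fisher market with budgets $B_i$ and scale-invariant spending: $b_{[m]}(p)=\|B\|_1$ and $b(tp)=b(p)$ for all $t>0$.
\item Quasi-linear Fisher market: buyer $i$ spends $B_i$ on a maximizer of $v_{ij}/p_j$ over $j\in\{0\}\cup[m]$, breaking ties by a fixed order. Here $v_{i0}=p_0=1$, and option $0$ means keeping the money.
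\end{enumerate}
\end{definition}
Type (M2) contains all WGS Fisher markets with homothetic, budget-exhausting demand. Since $s$ need not be continuous, we define equilibria by convexification.
\begin{definition}[CE Prices and Approximate CE Prices]\label{def:CE}
A vector $p^*>0$ is a CE price vector if $0$ lies in the convex hull of the limits of sequences $s(q^k)$ with $q^k\to p^*$. A vector $p$ is an $\epsilon$-CE price vector if some convex combination of vectors $z(q)$, with $e^{-\epsilon}p\leq q\leq e^{\epsilon}p$, has all its entries in $[-\epsilon,\epsilon]$.
\end{definition}
For continuous demand, the first condition is $z(p^*)=0$. The second says that the market nearly clears when agents receive averages of bundles that are optimal at nearby prices.

The main discontinuous examples are \textit{spending constraint utilities} \cite{dv}. Agent $i$ has an income $M_i(p)>0$, which is a budget or the value of an endowment, and a finite set $A_i$ of segments. Segment $\ell$ has a good $j(\ell)$, a rate $v_\ell>0$, and a cap $\beta_\ell\in(0,1]$, where $\sum_{\ell\in A_i}\beta_\ell\geq1$. The agent spends fractions $\lambda_\ell\in[0,\beta_\ell]$ of its income, summing to $1$, so as to maximize $\sum_\ell\lambda_\ell v_\ell/p_{j(\ell)}$. Linear utilities have one segment of cap $1$ for each valued good. Quasi-linear utilities have one more, for option $0$. A CE \textit{in the usual sense} consists of prices and optimal fractions that clear the market.
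\begin{lemma}\label{le:examples}
Let each agent break ties by a fixed order on its segments. Then spending constraint exchange economies, spending constraint Fisher markets, and quasi-linear Fisher markets are WGS markets. Moreover, positive prices that form a CE in the usual sense satisfy Definition~\ref{def:CE}.
\end{lemma}
Arbitrary tie-breaking is treated in Remark~\ref{re:ties}.

Time proceeds in rounds. In each round, all sellers post prices simultaneously. Seller $j$ then observes a number within $\xi$ of $s_j(p)$, chosen by an adversary, and nothing else. A process is \textit{uncoupled} if the price posted by a seller depends only on its initial price $p_j^0$, its own observations, the round number, and public parameters. Our public parameters are $m$, $\epsilon$, and the following bound $P\geq2$.
\begin{Assumption}\label{ass:range}
There is a CE price vector $p^*$ with $\1\leq p^0\leq p^*\leq P\1$. In a Fisher market, we also have $2p^0\leq p^*$ and $\|B\|_1\leq P$.
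\end{Assumption}
In an exchange economy, $p^*$ can be scaled, so any starting point is allowed for a suitable $P$ and unit of money. In a Fisher market, the sellers start below equilibrium. For linear and quasi-linear utilities, suitable explicit bounds are recalled in \cite[Sec.~2]{cjs}.
\begin{Fact}[Properties of WGS Markets]\label{fact:basic}
Let $\Sigma=6mP$. The following hold:
\begin{enumerate}[{\rm (i)},itemsep=0.5pt,leftmargin=*]
\item For each $T\subseteq[m]$, $s_T$ is nonincreasing in the prices inside $T$ and nondecreasing in the prices outside $T$. In a Fisher market, so is $b_T$.
\item For $t\geq1$, we have $s(tp)\leq ts(p)$. In a Fisher market, $b(tp)\leq b(p)$.
\item If $p\leq eP\1$, then $\|s(p)\|_1\leq\Sigma$.
\end{enumerate}
\end{Fact}

\section{Unified Continuous Formulation}\label{sec:formulation}
From now on we use logarithmic coordinates $p_j=p^0_je^{x_j}$ and write $s(x)$, $b(x)$, and $z(x)$. Let $x^*\geq0$ correspond to $p^*$. We call $x$ \textit{admissible} if $x\leq x^*+\frac12\1$.

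When a buyer is indifferent between two goods, an arbitrarily small price change moves the entire budget. Hence there may be no prices at which $s$ is small. To remove these jumps, fix a tick size $\delta\in(0,1/8]$ and define the \textit{roundings} of $x$ and the \textit{averaged surplus} by
\begin{equation}\label{eq:average}
[x]_\theta=\delta\lceil x/\delta-\theta\1\rceil\quad\text{for }\theta\in[0,1),\qquad\qquad \bs(x)=\int_0^1s([x]_\theta)\,d\theta .
\end{equation}
If $x=y+\delta f$ with $y\in\delta\Z^m$ and $f\in[0,1)^m$, then $[x]_\theta=y+\delta\1_{\{j:f_j>\theta\}}$. Thus $\bs(x)$ is a convex combination of the surpluses at no more than $m+1$ grid points, each within $\delta$ of $x$ in every coordinate.
\begin{Fact}[Properties of the Averaged Surplus]\label{fact:average}
The following hold:
\begin{enumerate}[{\rm (i)},itemsep=0.5pt,leftmargin=*]
\item Monotonicity: $\bs_j$ is nondecreasing in $x_k$ for $k\neq j$, and $\bs_{[m]}$ is nonincreasing in $x$.
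\item Scaling: $\bs_j(x+t\1)\leq\bs_j(x)+2t\,\bs_j(x)^++2\delta\Sigma$ for admissible $x$ and $t\in[0,1/2]$.
\item Continuity: $|\bs_j(x)-\bs_j(x')|\leq2\Sigma\|x-x'\|_1/\delta$ for admissible $x,x'$.
\end{enumerate}
\end{Fact}
The Lipschitz constant in (iii) is very large, but only its logarithm will enter our bounds. The next lemma reduces our task to making the positive surpluses small while keeping every raised good over-demanded.
\begin{lemma}[Comparison with CE]\label{le:compare}
\begin{enumerate}[{\rm (i)},itemsep=0.5pt,leftmargin=*]
\item If $\bs_j(x)>0$ whenever $x_j>0$, then $x\leq x^*+2m\delta\1$.
\item In a Fisher market, if $\sigma=\|\bs(x)^+\|_1\leq1/2$, then $x\geq x^*-(2m\delta+2\sigma)\1$.
\end{enumerate}
\end{lemma}
We now come to the property that replaces communication. Suppose that a group $R$ of sellers moves its prices up and down, and that the remaining sellers barely notice. Then, throughout a box of that size, neither group is much affected by the other.
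\begin{lemma}[Decoupling]\label{le:decouple}
Let $(R,U)$ be a partition of $[m]$, $y\in\R^m$, $a\in(0,1/2]$, and $Q=y+[0,a]^m$. Put $\kappa=s_U(y+a\1_R)-s_U(y-a\1_R)\geq0$. If $w,w'\in Q$ agree on $A$, where $A$ is $R$ or $U$, then
\[
\sum_{j\in A}|s_j(w)-s_j(w')|\leq2\kappa+2a\inf_{q\in Q}s_R(q)^+ .
\]
\end{lemma}
The last term is an income effect and arises only in exchange economies. It is proportional to the current imbalance of the market, so it shrinks as the process converges.

\section{Uncoupled Price Adjustment}\label{sec:upm}
Each seller keeps a \textit{reference} log-price $x_j$, which never decreases. The method runs in phases, and each phase halves a public upper bound $H$ on the total positive surplus. A phase consists of sweeps through $2m$ thresholds. At threshold $\tau$, a line search $\cL(\tau)$ raises the prices of the goods whose surplus exceeds $\tau$ until some surplus reaches $\tau$.
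\begin{empheq}[box=\fbox]{align*}
&\textbf{Uncoupled Price-adjustment Method (UPM)}\\
\textbf{Parameters:}\quad&\epsilon\in(0,1/2];\quad \Sigma=6mP;\quad D=\lceil\log P\rceil+1;\quad N=2^{15}m^3D;\\
&K=\text{the least positive integer with }2^K\geq2^{21}m^7K\Sigma/\epsilon;\\
&\bar\eta=2^{-11}m^{-2};\quad\delta=2^{-K}\bar\eta;\quad\underline\eta=2^{-K}\delta;\quad\xi=2^{-K}\Sigma.\\
\textbf{Initialization:}\quad&x=0;\quad H=\Sigma.\\
\textbf{Stopping Criterion:}\quad&H\leq\epsilon/8.\\
\textbf{Sweep Step:}\quad&h=H/(2m);\quad\gamma=h/(4m);\\
&\text{repeat $N$ times: run $\cL(\tau)$ for }\tau=h/2,\ h/2+\gamma,\ \ldots,\ h-\gamma.\\
\textbf{Halving Step:}\quad&H\leftarrow H/2.
\end{empheq}
We have $K=\cO(\log(mP/\epsilon))$, and the minimality of $K$ gives $\xi>\epsilon/(2^{22}m^7K)$. The analysis uses one more constant:
\begin{equation}\label{eq:nu}
\nu=8m^3\xi\leq\frac{\epsilon}{2^{18}m^4K}.
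\end{equation}

UPM can be read as a sequence of price experiments. Over-demanded sellers try a small increase. A seller who is pushed across the threshold hesitates and moves its price back and forth, and those who feel this hesitate too. Hesitant sellers return to their old prices, and the others keep the increase. Every posted price is within a factor $e^{3\bar\eta}$ of the reference price.
\begin{theorem}\label{th:main}
Consider a WGS market that satisfies Assumption~\ref{ass:range}, with observation errors at most $\xi$. UPM is uncoupled, each seller stores its initial price and $\cO(1)$ numbers of $\cO(K)$ bits, and the method stops after
\[
\cO(m^6DK^3)=\cO\big(m^6\log^4(mP/\epsilon)\big)
\]
rounds. The final point $x$ and the corresponding prices $p$ satisfy the following:
\begin{enumerate}[{\rm (i)},itemsep=0.5pt,leftmargin=*]
\item $\|\bs(x)\|_1\leq\epsilon/4$, and $p$ is an $\epsilon$-CE price vector;
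\item $p\leq e^{\epsilon}p^*$;
\item in a Fisher market, $p\geq e^{-\epsilon}p^*$.
\end{enumerate}
\end{theorem}
This answers (Q1). Note that the number of agents does not appear in the bound.
\begin{remark}[Arbitrary Tie-Breaking]\label{re:ties}
UPM posts only points of the countable grid $\delta\Z^m$. Suppose that the actual demand agrees with $s$ outside a set of measure zero. Let each seller multiply its initial price by a private uniform factor from $[1,e^{\delta}]$. Then, with probability $1$, no grid point lies in that set, and Theorem~\ref{th:main} applies with the perturbed $p^0$. In the markets of Lemma~\ref{le:examples}, ties that affect demand occur only on finitely many hyperplanes. Hence the agents may break them adversarially.
\end{remark}

\subsection{Construction of the Line Search}\label{subsec:construction}
The line search is built from two procedures. We write them in vector notation, but seller $j$ uses only the $j$-th coordinate of each vector and its own membership in each set. Every procedure lasts a fixed number of rounds, so the sellers stay synchronized.

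The first procedure spreads an alarm from a set of sources. Its tolerance grows with time, so that noise cannot restart an alarm that has stopped spreading.
\begin{algorithm}[htbp]
\caption{Alarm Procedure $\cA(y,a,R_0)$}\label{al:alarm}
\begin{algorithmic}[1]
\REQUIRE Grid point $y\in\delta\Z^m$, amplitude $a\in\delta\Z\cap(0,1/2]$, sources $R_0\subseteq[m]$
\STATE $R=R_0$
\FOR{$r=1,\ldots,m$}
\STATE Post $y+a\1_R$ for one round and $y-a\1_R$ for one round
\STATE Each $j\notin R$ whose first observation exceeds its second by more than $4r\xi$ joins $R$
\ENDFOR
\ENSURE $R$
\end{algorithmic}
\end{algorithm}
\begin{lemma}[Property of $\cA$]\label{le:alarm}
The output $R$ contains $R_0$, and it is empty if $R_0$ is. If $w,w'\in Q=y+[0,a]^m$ agree on $A$, where $A$ is $R$ or $[m]\setminus R$, then
\[
\sum_{j\in A}|s_j(w)-s_j(w')|\leq8m^2\xi+2a\inf_{q\in Q}s_R(q)^+ .
\]
\end{lemma}
The second procedure lets each seller measure its averaged surplus. The difficulty is that the integrand in \eqref{eq:average} jumps at the fractional parts of the \textit{other} sellers' log-prices, which the seller does not know. The sellers therefore scan $[0,1]$ from left to right by dyadic intervals, and split an interval whenever an alarm reports a jump inside it. Different sellers may end up with different partitions, but only if they are decoupled.
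\begin{algorithm}[htbp]
\caption{Measurement Procedure $\cM(w)$}\label{al:measure}
\begin{algorithmic}[1]
\REQUIRE Point $w\in\underline\eta\Z^m$
\STATE $y=\delta\lfloor w/\delta\rfloor$, $f=(w-y)/\delta$; every seller $j$ is unfinished, with $I_j=[0,1]$ and $\hat s_j=0$
\FOR{$2mK+1$ iterations}
\STATE $R=\cA(y,\delta,\{j\text{ unfinished}:f_j\text{ lies in the interior of }I_j\})$ \COMMENT{All sellers relay the alarm}
\STATE For one round, each unfinished $j$ with $f_j\geq\max I_j$ posts $y_j+\delta$, and every other $j$ posts $y_j$
\FOR{each unfinished $j$ in parallel}
\IF{$j\in R$ and $|I_j|>2^{-K}$}
\STATE Replace $I_j$ by its left half
\ELSE
\STATE Add $|I_j|$ times the observation of Line 4 to $\hat s_j$
\STATE If $\max I_j=1$, finish; otherwise replace $I_j$ by the longest dyadic interval starting at $\max I_j$
\ENDIF
\ENDFOR
\ENDFOR
\ENSURE $\hat s$
\end{algorithmic}
\end{algorithm}
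\begin{lemma}[Property of $\cM$]\label{le:measure}
If $w$ is admissible, then every seller finishes and $\|\cM(w)-\bs(w)\|_\infty\leq\nu$.
\end{lemma}
The line search is a bisection in which the alarm serves as a veto.
\begin{algorithm}[htbp]
\caption{Line Search $\cL(\tau)$}\label{al:search}
\begin{algorithmic}[1]
\REQUIRE Threshold $\tau$, current reference point $x$
\STATE $S=\{j:\cM(x)_j>\tau\}$
\FOR{$\eta=\bar\eta,\ \bar\eta/2,\ \ldots,\ \underline\eta$}
\STATE $\hat s=\cM(x+\eta\1_S)$
\STATE Seller $j$ \textit{objects} if $j\in S$ and $\hat s_j\leq\tau$, or if $j\notin S$ and $\hat s_j>\tau$
\STATE $R=\cA\big(\delta\lfloor x/\delta\rfloor,\ \delta\lceil2\eta/\delta\rceil+\delta,\ \{j:j\text{ objects}\}\big)$
\STATE $x\leftarrow x+\eta\1_{S\setminus R}$
\ENDFOR
\end{algorithmic}
\end{algorithm}

In a phase with bound $H$, we call $x$ \textit{regular} if $x\geq0$, $\|\bs(x)^+\|_1\leq H$, and $\bs_j(x)>0$ whenever $x_j>0$. By Lemma~\ref{le:compare}~(i), a regular point satisfies $\|x\|_1\leq mD$, and all points of $x+[0,2\bar\eta]^m$ are admissible. Since $H>\epsilon/8$ in every phase, \eqref{eq:nu} gives
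\begin{equation}\label{eq:scales}
H=8m^2\gamma,\qquad h=4m\gamma,\qquad\bar\eta H=\frac{\gamma}{256},\qquad\nu\leq\frac{\gamma}{2^{12}m^2K}.
\end{equation}
The next lemma says that, up to a small error, every surplus moves toward $\tau$ without crossing it, and that one of them arrives.
\begin{lemma}[Property of $\cL$]\label{le:search}
Let $\cL(\tau)$, with $\tau\in[h/2,h-\gamma]$, start at a regular point $x$ and end at $x'$. Put $u=\bs(x)$ and $u'=\bs(x')$. Let $\Gamma$ be the sum of those steps $\eta$ at which some reference price is raised, so that $\Gamma\leq\|x'-x\|_1$. The following hold:
\begin{enumerate}[{\rm (i)},itemsep=0.5pt,leftmargin=*]
\item The point $x'$ is regular, $\|(u')^+\|_1\leq\|u^+\|_1$, and $u'_{[m]}\leq u_{[m]}$.
\item There is a vector $\tilde u$, with each $\tilde u_j$ between $u_j$ and $\tau$, such that $\|u'-\tilde u\|_1\leq\mathcal E\mathrel{:=}10H\Gamma+6mK\nu$.
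\item At least one of the following holds: {\rm (a)} $u\leq h\1$; {\rm (b)} $\Gamma\geq\bar\eta$; {\rm (c)} $|u'_k-\tau|\leq\gamma/4$ for some $k$.
\end{enumerate}
\end{lemma}

\subsection{Convergence Analysis}
A single line search may achieve nothing, because some surplus may already be at the threshold. A sweep, however, has $2m$ thresholds and only $m$ sellers to stop at them. Some sellers must therefore travel from one threshold to another, and this lowers a potential.
\begin{lemma}\label{le:phase}
A phase with bound $H$ that starts at a regular point ends at a point that is regular for the bound $H/2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{le:search}~(i), all line searches of the phase start and end at regular points, and $\|\bs^+\|_1$ never increases. If case (a) of Lemma~\ref{le:search}~(iii) ever occurs, then $\|\bs^+\|_1\leq mh=H/2$ from then on, and we are done. Suppose that it never occurs.

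Let $c(t)=\min\{t^+,h\}$, applied coordinatewise to vectors. Let $\phi(t)=\int_0^tc(r)\,dr$ and $\Phi(u)=\sum_j\phi(u_j)$. Then $\phi$ is $h$-Lipschitz, and $0\leq\Phi(\bs(x))\leq hH$ at regular points. If $t'$ lies between $t$ and $\tau\in[0,h]$, then
\[
\phi(t)-\phi(t')-\tau(t-t')=\int_{t'}^t(c(r)-\tau)\,dr\geq\int_{t'}^t(c(r)-c(t'))\,dr\geq\tfrac12(c(t)-c(t'))^2 .
\]
Apply this to $u_j$ and $\tilde u_j$ in one line search and sum over $j$. Since $u_{[m]}-\tilde u_{[m]}\geq u_{[m]}-u'_{[m]}-\mathcal E\geq-\mathcal E$, we get $\Phi(u)-\Phi(\tilde u)\geq\frac12\|c(u)-c(\tilde u)\|_2^2-h\mathcal E$. Replacing $\tilde u$ by $u'$ changes each side by at most $h\mathcal E$. Hence
\begin{equation}\label{eq:drop}
\Phi(u)-\Phi(u')\geq\tfrac12\|c(u)-c(u')\|_2^2-3h\mathcal E .
\end{equation}

The values $\Gamma$ sum to at most $mD$ over the phase. So case (b) occurs in at most $N_0=mD/\bar\eta=2048m^3D$ sweeps. Consider any other sweep, and let $u^i$ be the averaged surplus after its $i$-th line search, which has threshold $\tau_i$. For each $i\in[2m]$, case (c) gives a seller $k_i$ with $|c(u^i_{k_i})-\tau_i|\leq\gamma/4$. Suppose that $i<i'$ are consecutive occurrences of a seller $k$ in the sequence $k_1,\ldots,k_{2m}$. Then $c(u^{i'}_k)-c(u^i_k)\geq(i'-i)\gamma/2$, and the Cauchy--Schwarz inequality gives
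\[
\sum_{l=i+1}^{i'}\big(c(u^l_k)-c(u^{l-1}_k)\big)^2\geq\frac{(i'-i)\gamma^2}{4}\geq\frac{\gamma^2}{4}.
\]
There are at least $m$ such pairs, and they involve disjoint terms. Thus the quadratic terms in \eqref{eq:drop} sum to at least $m\gamma^2/8$ over the sweep.

Summing \eqref{eq:drop} over all $2mN$ line searches and using \eqref{eq:scales}, we obtain
\[
32m^3\gamma^2=hH\geq(N-N_0)\frac{m\gamma^2}{8}-3h\big(10HmD+12m^2NK\nu\big)\geq(N-N_0)\frac{m\gamma^2}{8}-960m^4D\gamma^2-N\frac{m\gamma^2}{16}.
\]
Dividing by $m\gamma^2/16$ gives $N\leq2N_0+15360m^3D+512m^2<2^{15}m^3D$, a contradiction.\qed
\end{proof}
\begin{proof}[of Theorem~\ref{th:main}]
The point $x=0$ is regular for $H=\Sigma$. By Lemma~\ref{le:phase}, the final point satisfies $x\geq0$, $\|\bs(x)^+\|_1\leq\epsilon/8$, and $\bs_j(x)>0$ whenever $x_j>0$. Since $2m\delta\leq\epsilon/4$, Lemma~\ref{le:compare} gives (ii) and (iii).

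In an exchange economy, $\bs_{[m]}=0$, so $\|\bs(x)\|_1\leq\epsilon/4$. In a Fisher market, (iii) and $p^*\geq2p^0$ give $x>0$. Hence $\bs(x)>0$ and $\|\bs(x)\|_1\leq\epsilon/8$. Finally, $p_j\geq1$ and $|z_j([x]_\theta)-s_j([x]_\theta)/p_j|\leq2\delta\Sigma$. It follows that $|\int_0^1z_j([x]_\theta)\,d\theta|\leq\epsilon/4+2\delta\Sigma\leq\epsilon$, which proves (i).

An alarm takes $2m$ rounds, a measurement $\cO(m^2K)$ rounds, and a line search $\cO(m^2K^2)$ rounds. There are $2mN=\cO(m^4D)$ line searches per phase and at most $K$ phases. A seller stores $x_j$, one dyadic interval, one partial sum, one observation, and a constant number of flags and counters. Each fits in $\cO(K)$ bits, where we count the rounding of an observation as part of its error.\qed
\end{proof}
\begin{remark}[Lipschitz Demand]
Suppose that $|s_j(w)-s_j(w')|\leq G\|w-w'\|_\infty$ for $w,w'\leq x^*+\1$. Take $\Sigma=\max\{6mP,G\}$. Then one observation at $\delta\lfloor w/\delta\rfloor$ is within $G\delta+\xi\leq\nu$ of $\bs_j(w)$ and can replace $\cM(w)$. The same proof gives $\|z(x)\|_\infty\leq\epsilon$ after $\cO(m^5D\log^2(m\Sigma/\epsilon))$ rounds. For CES utilities with elasticity $E\geq1$, we have $G=\cO(EmP)$, so the elasticity enters only through its logarithm.
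\end{remark}

\section{Recovery of Exact CE}\label{sec:exact}
For the markets of Lemma~\ref{le:examples}, the sellers can turn their approximate prices into exact ones without learning anything further.
\begin{theorem}[Recovery of Exact CE]\label{th:exact}
Consider a spending constraint exchange economy, a spending constraint Fisher market, or a quasi-linear Fisher market. Suppose that its data are rational, with encoding length at most $L$, and that it has a CE with positive prices. Then sellers who know only $m$ and $L$ obtain the prices of an exact CE by running UPM for $\poly(L)$ rounds and rounding their own prices in time $\poly(L)$. This holds deterministically if ties are broken by fixed orders. Under arbitrary tie-breaking, it holds with probability $1$ for randomized initial prices.
\end{theorem}
Linear Fisher markets and linear exchange economies are special cases, so (Q2) is answered with no dependence on a gap such as $\Delta^*$. An exchange economy may have many equilibria, and separate rounding could fail if the prices approached an arbitrary one. Theorem~\ref{th:main}~(ii) prevents this by forcing the prices toward a cheapest CE.

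We use the following standard consequences of Cramer's rule, Farkas's lemma, and Hoffman's bound; see \cite{hoffman} and \cite[Chapter 10]{schrijver}.
\begin{Fact}\label{fact:lp}
For a rational system of linear inequalities of encoding length $\Lambda$, the following hold with $C=2^{\poly(\Lambda)}$. Every vertex has encoding length $\poly(\Lambda)$. If a point violates each inequality by at most $\sigma<1/C$, then the system has a solution within distance $C\sigma$ of that point.
\end{Fact}
\begin{proof}[of Theorem~\ref{th:exact}]
In this proof, CE is meant in the usual sense; by Lemma~\ref{le:examples}, Theorem~\ref{th:main} applies to every such CE with positive prices. For two sets $A^+,A^-$ of segments, let $\cF(A^+,A^-)$ be the polyhedron of prices $q$ and expenditures $g$ defined by
\begin{gather*}
0\leq g_\ell\leq\beta_\ell M_i(q)\quad(\ell\in A_i),\qquad\sum_{\ell\in A_i}g_\ell=M_i(q),\qquad\sum_{\ell:\,j(\ell)=j}g_\ell=q_j\quad(j\in[m]),\\
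g_\ell=0\quad(\ell\notin A^+),\qquad g_\ell=\beta_\ell M_i(q)\quad(\ell\in A_i\setminus A^-),\\
v_\ell\,q_{j(\ell')}\geq v_{\ell'}\,q_{j(\ell)}\quad(\ell\in A_i\cap A^+,\ \ell'\in A_i\cap A^-),
\end{gather*}
for all agents $i$, where $q_0=1$. In an exchange economy, we add $q\geq\1$. The last line says that no used segment is worse than an unsaturated one. Hence every point with $q>0$ is a CE. Conversely, every CE with $q>0$ (with $q\geq\1$ in an exchange economy) lies in one of these polyhedra. Each of them lies in the nonnegative orthant and has encoding length $\poly(L)$.

\textit{Fisher markets.} Any two positive CE price vectors satisfy Assumption~\ref{ass:range} for a common unit of money and a common $P$. Letting $\epsilon\to0$ in Theorem~\ref{th:main}~(ii) and (iii) shows that they are equal. Call this vector $p^*$. By convexity, a polyhedron that contains a point with $q=p^*$ has $q=p^*$ at all its points, and in particular at a vertex. So $p^*$ has encoding length $\poly(L)$. After a rescaling of money by $2^{\poly(L)}$, we have $4\cdot\1\leq p^*\leq P\1$ and $\|B\|_1\leq P$ with $P=2^{\poly(L)}$. Start UPM from $p^0=\1$, or from the perturbation in Remark~\ref{re:ties}. Its output satisfies $\|p-p^*\|_\infty\leq2\epsilon P$.

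\textit{Exchange economies.} Let $p^*$ minimize $q_{[m]}$ over all CE price vectors $q\geq\1$, chosen at a vertex of one of the polyhedra. It has encoding length $\poly(L)$. Start UPM as above, with $P=2^{\poly(L)}$ such that $e^{\delta}p^*\leq P\1$. Theorem~\ref{th:main}~(ii), applied to the CE $e^{\delta}p^*$, gives $p\leq e^{2\epsilon}p^*$.

For a lower bound, let $g$ be the average of the expenditures at the roundings $[x]_\theta$. Let $A^+$ contain the segments that are used at some rounding, and $A^-$ those that are unsaturated at some rounding. We claim that $(p,g)$ violates each constraint of $\cF(A^+,A^-)$ by at most $2^{\poly(L)}\epsilon$. For all but the last line, this holds because $p\geq\1$, $\|\bs(x)\|_1\leq\epsilon$, and rounding changes prices and incomes by a factor of at most $e^{\delta}$. For the last line, let $\alpha_i(q)$ be the largest $\alpha$ such that the segments in $A_i$ with $v_\ell/q_{j(\ell)}\geq\alpha$ have total cap at least $1$. At prices $q$, used segments have $v_\ell/q_{j(\ell)}\geq\alpha_i(q)$, and unsaturated segments have $v_\ell/q_{j(\ell)}\leq\alpha_i(q)$. Rounding also changes $\alpha_i$ by a factor of at most $e^{\delta}$. Therefore $v_\ell/p_{j(\ell)}\geq e^{-4\delta}v_{\ell'}/p_{j(\ell')}$ for $\ell\in A_i\cap A^+$ and $\ell'\in A_i\cap A^-$, and the claim follows.

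For $\epsilon\leq2^{-\poly(L)}$, Fact~\ref{fact:lp} now gives $\rho=2^{\poly(L)}\epsilon$ and a CE price vector $q\geq\1$ such that $\|p-q\|_\infty\leq\rho$ and $p\leq p^*+\rho\1$. The numbers $p_j^*+\rho-p_j$ are nonnegative. Since $p^*_{[m]}\leq q_{[m]}$, their sum is at most $2m\rho$. Hence $\|p-p^*\|_\infty\leq2m\rho$.

\textit{Rounding.} In both cases, the entries of $p^*$ have denominators at most a known number $W=2^{\poly(L)}$, and some $\epsilon=2^{-\poly(L)}$ ensures $\|p-p^*\|_\infty<1/(4W^2)$. Then $p^*_j$ is the only fraction with denominator at most $W$ within $1/(2W^2)$ of $p_j$. Seller $j$ finds it by continued fractions \cite[Chapter 6]{schrijver}. As $\log P$ and $\log(1/\epsilon)$ are $\poly(L)$, so is the number of rounds. Remark~\ref{re:ties} covers arbitrary tie-breaking.\qed
\end{proof}

\section{Conclusion and Future Directions}\label{sec:conclusion}
We showed that sellers who see only their own excess demand can find a CE in polynomial time in every WGS exchange economy, and in homothetic WGS and quasi-linear Fisher markets. For linear, quasi-linear, and spending constraint utilities, they find it exactly. The coordination that earlier polynomial-time algorithms assign to an auctioneer can be carried out through small price changes, because sellers who cannot feel each other need not agree.

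Three problems remain open: (i) removing the common clock; (ii) lowering the exponent of $m$, which we have not optimized; (iii) treating WGS Fisher markets beyond (M2) and (M3). For (iii), Theorem~\ref{th:main} applies if money is given a price setter of its own and the resulting exchange economy is WGS. Without such a participant, influence between goods can be one-directional, and Lemma~\ref{le:decouple} can fail.

\appendix
\bigskip\noindent
Appendices~\ref{app:model}, \ref{app:formulation}, and \ref{app:upm} contain the proofs omitted from Sec.~\ref{sec:model}, \ref{sec:formulation}, and \ref{sec:upm}.

\section{Missing Proofs of Sec.~\ref{sec:model}}\label{app:model}
\subsection{Proof of Lemma~\ref{le:examples}}
An agent sorts its segments by decreasing $v_\ell/p_{j(\ell)}$, using the fixed order on ties, and fills them greedily. If the prices of goods other than $j$ rise, then no segment of $j$ gains a predecessor, and the income does not fall. So the spending on $j$ does not fall, which is WGS. In the absence of option $0$, the fractions do not change when all prices are scaled, and all income is spent. This gives (M1) or (M2). The quasi-linear case is (M3) by definition.

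Let $(p^*,\lambda^*)$ be a CE in the usual sense, and let $d\in\R^m$ and $d_0=0$. An agent's optimal fractions depend only on the order of the ratios $v_\ell/p_{j(\ell)}$. Hence they also maximize $\sum_\ell\lambda_\ell(\log v_\ell-\log p_{j(\ell)})$. Let $\lambda^t$ be the fractions chosen at the prices $p^*_je^{td_j}$, where $t>0$. Adding the optimality inequalities of $\lambda^t$ and $\lambda^*$ gives
\[
\sum_{\ell\in A_i}(\lambda^t_\ell-\lambda^*_\ell)\,d_{j(\ell)}\leq0 .
\]
Multiply by $M_i(p^*)$, sum over $i$, and let $t\to0$ along a subsequence on which $\lambda^t$ converges. Since $\lambda^*$ clears the market, we obtain a limit point $\sigma$ of $s$ at $p^*$ with $d^\top\sigma\leq0$. The set of limit points is compact and $d$ was arbitrary. Thus no hyperplane strictly separates $0$ from this set, and $0$ lies in its convex hull.\qed

\subsection{Proof of Fact~\ref{fact:basic}}
(i) Total spending is constant in (M2). It is nonincreasing in (M3), because a buyer who chooses option $0$ still does so at higher prices. Thus $s_{[m]}$ is nonincreasing in all three types. By WGS, $s_T$ is nondecreasing in the prices outside $T$. Consequently $s_T=s_{[m]}-s_{[m]\setminus T}$ is nonincreasing in the prices inside $T$. The same argument applies to $b_T$ in a Fisher market.

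(ii) The claim holds with equality in (M1). In (M3), scaling up all prices preserves the order among the goods, so each buyer keeps its choice or switches to option $0$. Hence $b(tp)\leq b(p)$ in both Fisher types, and $s(tp)\leq b(p)-tp\leq ts(p)$.

(iii) In (M1), $s\geq-p$ and $s_{[m]}=0$ give $\|s\|_1\leq2p_{[m]}\leq2emP$. In a Fisher market, $\|s\|_1\leq\|B\|_1+p_{[m]}\leq P+emP$.\qed

\section{Missing Proofs of Sec.~\ref{sec:formulation}}\label{app:formulation}
\subsection{Proof of Fact~\ref{fact:average}}
(i) The $j$-th coordinate of $[x]_\theta$ is a nondecreasing function of $x_j$ alone. Apply WGS and Fact~\ref{fact:basic}~(i) for each $\theta$ and integrate.

(ii) Define $[x]_\theta$ by the same formula for all real $\theta$. Then $[x+t\1]_\theta=[x]_{\theta-t/\delta}$, and $[x]_{\theta-k}=[x]_\theta+k\delta\1$ for integers $k$. For each $\theta\in[0,1)$, let $k(\theta)$ be the integer with $\theta-k(\theta)\in[-t/\delta,1-t/\delta)$. Then $k(\theta)\geq0$ and $|k(\theta)\delta-t|<\delta$, so $|e^{k(\theta)\delta}-e^t|\leq2\delta$. By Fact~\ref{fact:basic}~(ii) and (iii),
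\[
\bs_j(x+t\1)=\int_0^1s_j\big([x]_\theta+k(\theta)\delta\1\big)\,d\theta\leq\int_0^1e^{k(\theta)\delta}s_j([x]_\theta)\,d\theta\leq e^t\bs_j(x)+2\delta\Sigma .
\]
The claim follows from $0\leq e^t-1\leq2t$.

(iii) The $j$-th coordinates of $[x]_\theta$ and $[x']_\theta$ differ on a set of $\theta$ of measure at most $|x_j-x'_j|/\delta$. Wherever the roundings differ, the integrands differ by at most $2\Sigma$.\qed

\subsection{Proof of Lemma~\ref{le:compare}}
(i) Put $d=x-x^*$ and suppose that $\max_jd_j>2m\delta$. The numbers $d_j$ cut $[0,\max_jd_j]$ into at most $m$ intervals. Let $t$ be the midpoint of a longest one. Then $t>\delta$, every $d_j$ is more than $\delta$ away from $t$, and $T=\{j:d_j>t\}$ is nonempty.

Fix $\theta$. For all $q$ close enough to $x^*$, the point $[x]_\theta$ lies above $q+t\1$ on $T$ and below it outside $T$. Fact~\ref{fact:basic}~(i) and (ii) give
\[
s_T([x]_\theta)\leq s_T(q+t\1)\leq e^ts_T(q).
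\]
Taking limits $q\to x^*$ and convex combinations, we get $s_T([x]_\theta)\leq0$. Hence $\bs_T(x)\leq0$. But every $j\in T$ has $x_j>x^*_j\geq0$, and so $\bs_j(x)>0$. This is a contradiction.

(ii) Let $k$ maximize $x^*_j-x_j$, and suppose that the maximum $\rho$ exceeds $2m\delta$. Choose $t$ and $T\ni k$ as in (i), with $d=x^*-x$. For $q$ close to $x^*$, the point $[x]_\theta$ lies below $q-t\1$ on $T$ and above it outside $T$. Therefore $b_T([x]_\theta)\geq b_T(q-t\1)\geq b_T(q)$. Taking limits and convex combinations gives $b_T([x]_\theta)\geq p^*_T$. At $[x]_\theta$, every good in $T$ costs less than at $p^*$, and good $k$ costs at most $e^{\delta-\rho}p^*_k$. Since $p_k^*\geq1$, we obtain
\[
\sigma\geq\bs_T(x)\geq p^*_k(1-e^{\delta-\rho})\geq1-e^{\delta-\rho}.
\]
Thus $\rho\leq\delta-\log(1-\sigma)\leq\delta+2\sigma$.\qed

\subsection{Proof of Lemma~\ref{le:decouple}}
Write $y^\pm=y\pm a\1_R$. Suppose that $w,w'\in Q$ agree on $A$. By WGS, for $j\in A$, both $s_j(w)$ and $s_j(w')$ lie between $s_j(\min\{w,w'\})$ and $s_j(\max\{w,w'\})$. Hence the sum to be bounded is at most the oscillation (supremum minus infimum) of $s_A$ over $Q$. The same holds with $b$ in place of $s$, because the prices in $A$ do not change. For the same reason, $\kappa=b_U(y^+)-b_U(y^-)$.

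\textit{Type (M1).} Since $s_R=-s_U$, both functions have the same oscillation $\omega$. By Fact~\ref{fact:basic}~(i), $s_U$ is largest at $y^+$ and smallest at $y+a\1_U=y^-+a\1$. Therefore
\[
\omega=s_U(y^+)-e^as_U(y^-)=\kappa-(e^a-1)s_U(y^-).
\]
For every $q\in Q$, we have $s_U(y^-)=s_U(y^+)-\kappa\geq s_U(q)-\kappa=-s_R(q)-\kappa$. It follows that $\omega\leq e^a\kappa+(e^a-1)s_R(q)\leq2\kappa+2a\,s_R(q)^+$.

\textit{Type (M2).} Here $b_R=\|B\|_1-b_U$. The function $b_U$ is largest at $y^+$ and smallest at $y^-+a\1$, where it equals $b_U(y^-)$. So both oscillations equal $\kappa$.

\textit{Type (M3).} Call a buyer \textit{crossing} if it buys a good $j\in U$ at some point of $Q$ and a good $k\in R$ at some point of $Q$. Moving from the first point to $y^+$ weakly lowers the prices in $U$ and weakly raises those in $R$. So at $y^+$, good $j$ still beats option $0$ and all of $R$, and the buyer buys in $U$. Moving from the second point to $y^-$ lowers the log-price of $k$ by at least $a$ and each log-price in $U$ by at most $a$. So at $y^-$, good $k$ still beats option $0$ and all of $U$, and the buyer buys in $R$.

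Thus a crossing buyer contributes its whole budget to $\kappa$. Every other buyer contributes a nonnegative amount, since its own demand is WGS. Hence the crossing buyers have total budget at most $\kappa$, and together they change $b$ by at most $2\kappa$ in $\ell_1$-norm.

A buyer who is not crossing spends nothing on one of the two sides throughout $Q$. Its choice is then its best option among the other side and option $0$, which depends only on the prices of that side. Its spending on the goods in $A$ is therefore the same at $w$ and $w'$.\qed

\section{Missing Proofs of Sec.~\ref{sec:upm}}\label{app:upm}
\subsection{Proof of Lemma~\ref{le:alarm}}
If $R_0$ is empty, the two posted points coincide. The observations then differ by at most $2\xi$, and nobody joins. The inequality is trivial in this case.

Otherwise, $R$ can grow at most $m-1$ times, so there is an iteration $r$ in which nobody joins. In that iteration, every seller outside $R$ has a true difference of at most $(4r+2)\xi$. As long as $R$ stays the same, so do the posted points, and the observed differences are at most $4(r+1)\xi$. Hence nobody joins later. The final set therefore has $\kappa\leq(m-1)(4m+2)\xi\leq4m^2\xi$, and Lemma~\ref{le:decouple} applies.\qed

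\subsection{Proof of Lemma~\ref{le:measure}}
Each seller performs a depth-first traversal of a binary tree of dyadic intervals, visiting one node per iteration and no node twice. The number $f_j$ is a multiple of $2^{-K}$, so it lies in the interior of at most $K$ dyadic intervals, all longer than $2^{-K}$. Hence seller $j$ is a source at most $K$ times, and at most $mK$ iterations have a source. By Lemma~\ref{le:alarm}, a seller splits an interval only in those iterations. Its tree thus has at most $2mK+1$ nodes. So it finishes, and its leaves partition $[0,1]$.

Fix a seller $j$. Let $C$ be the set of sellers that, in every iteration, are alarmed if and only if $j$ is. All members of $C$ hold the same interval at all times. Consider an iteration in which $j$ processes a leaf $I$, and let $w'$ be the point posted in Line 4. Either $|I|=2^{-K}$, or $j$ is not alarmed and so no member of $C$ is a source. In both cases, no $f_k$ with $k\in C$ lies in the interior of $I$. Hence $w'$ agrees with $[w]_\theta$ on $C$ for every $\theta$ in the interior of $I$.

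Both points lie in $y+[0,\delta]^m$. Change the coordinates $k\notin C$ one at a time. For each such $k$, some call of $\cA$ placed $j$ and $k$ on different sides. By Lemma~\ref{le:alarm}, changing coordinate $k$ changes $s_j$ by at most $8m^2\xi+2\delta\Sigma\leq(8m^2+1)\xi$. The observation of $j$ is therefore within $(m-1)(8m^2+1)\xi+\xi\leq\nu$ of $s_j([w]_\theta)$. Summing over the leaves with weights $|I|$ proves the lemma.\qed

\subsection{Proof of Lemma~\ref{le:search}}
Consider one iteration of the loop, with step $\eta$, that starts at a regular point $w$. Let $R$ be the alarmed set and $U=[m]\setminus R$. Write
\[
w^\circ=w+\eta\1_S,\qquad w'=w+\eta\1_{S\setminus R}
\]
for the trial point and the new point. Then $w'$ agrees with $w$ on $R$ and with $w^\circ$ on $U$. No seller in $U$ objects, and all measurements are accurate to within $\nu$ by Lemma~\ref{le:measure}.

The alarm has amplitude $a\leq2\eta+2\delta$, and its box $Q$ contains all roundings of all points of $w+[0,2\eta]^m$. In particular, $\inf_Qs_R\leq\bs_R(w)\leq H$. Apply Lemma~\ref{le:alarm} for each $\theta$ and integrate. If $q,q'\in w+[0,2\eta]^m$ agree on $A\in\{R,U\}$, we obtain
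\begin{equation}\label{eq:omega}
\sum_{j\in A}|\bs_j(q)-\bs_j(q')|\leq8m^2\xi+4\delta\Sigma+4\eta H\leq\omega\mathrel{:=}4\eta H+\nu .
\end{equation}
By \eqref{eq:scales}, $\omega\leq\gamma/32$.

(i) If $j$ is raised in this iteration, then $j\in S\cap U$. So $\bs_j(w')\geq\bs_j(w^\circ)-\omega\geq\tau-\nu-\omega>0$. If $j$ is not raised, then $\bs_j(w')\geq\bs_j(w)$ by Fact~\ref{fact:average}~(i). Thus $\bs_j(w')>0$ whenever $w'_j>0$, and the negative part of no surplus grows. The total $\bs_{[m]}$ does not grow either, and hence neither does the sum of the positive parts. So $w'$ is regular, and (i) follows by induction over the iterations.

(ii) Let $J_j$ be the closed interval with endpoints $u_j$ and $\tau$. Put $d_j(q)=\dist(\bs_j(q),J_j)$ and $d=\sum_jd_j$, so that $d(x)=0$. For $j\in U\cap S$, the absence of an objection and Fact~\ref{fact:average}~(i) and (ii) give
\[
\tau-\nu\leq\bs_j(w^\circ)\leq\bs_j(w+\eta\1)\leq\bs_j(w)+2\eta\,\bs_j(w)^++\nu .
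\]
For $j\in U\setminus S$, we have $\bs_j(w)\leq\bs_j(w^\circ)\leq\tau+\nu$. Since $\tau\in J_j$, both cases yield
\[
d_j(w^\circ)\leq d_j(w)+2\eta\,\bs_j(w)^++\nu\qquad\text{for all }j\in U .
\]
Now use \eqref{eq:omega} to compare $w'$ with $w$ on $R$ and with $w^\circ$ on $U$. We get
\[
d(w')\leq d(w)+2\omega+2\eta H+m\nu\leq d(w)+10\eta H+2m\nu .
\]
If no price is raised in the iteration, then $d(w')=d(w)$. There are $2K+1\leq3K$ iterations, so $d(x')\leq\mathcal E$. Take $\tilde u_j$ to be the point of $J_j$ nearest to $u'_j$. For later use, note that $\Gamma\leq2\bar\eta$ and \eqref{eq:scales} give $\mathcal E\leq\gamma/8$.

(iii) If $S$ is empty, then $u_j\leq\tau+\nu\leq h$ for all $j$, which is (a). If $S$ is nonempty and nobody ever objects, then the first iteration raises all of $S$ by $\bar\eta$, which gives (b).

Otherwise, consider the last iteration with an objection. Use the notation above for this iteration, and let $k\in R$ be an objector. All later iterations raise all of $S$, and their steps sum to $\eta-\underline\eta$. Hence
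\[
x'=w+\eta\1_{S\setminus R}+(\eta-\underline\eta)\1_S\in w+[0,2\eta]^m .
\]
This point agrees on $R$ with $w''=w+(\eta-\underline\eta)\1_S$. By \eqref{eq:omega}, $|u'_k-\bs_k(w'')|\leq\omega$. By Fact~\ref{fact:average}~(iii), $|\bs_k(w'')-\bs_k(w^\circ)|\leq2\Sigma m\underline\eta/\delta=2m\xi\leq\nu$.

If $k\in S$, its objection gives $\bs_k(w^\circ)\leq\tau+\nu$, and so $u'_k\leq\tau+\omega+2\nu$. On the other hand, $u_k\geq\tau-\nu$, so (ii) gives $u'_k\geq\tau-\nu-\mathcal E$. If $k\notin S$, the same argument gives $\tau-\omega-2\nu\leq u'_k\leq\tau+\nu+\mathcal E$. In both cases $|u'_k-\tau|\leq\gamma/4$, which is (c).\qed

\end{document}
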